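\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\IP}{\mathbf P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Random walk on critical free field clusters]{Subsequential scaling limits of simple random walk on critical free field clusters in dimensions three, four and five}
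\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider critical percolation for the Gaussian free field on the cable graph of $\bZ^d$, where $d=3,4,5$. Our first main result is that the incipient infinite cluster, equipped with its effective resistance metric, its volume measure and its embedding into $\bR^d$, is tight under rescaling, and that no subsequential limit degenerates. The same holds for the chemical distance. We deduce that the rescaled simple random walk on the cluster is tight, and that its subsequential limits are diffusions on random fractals continuously embedded into $\bR^d$. Exit times and return probabilities are determined up to tight factors in terms of the resistance scale.
\end{abstract}

\maketitle

\section{Introduction}

Random walk on a critical percolation cluster, the ``ant in the labyrinth'', is the basic example of anomalous diffusion. Kesten \cite{Ke} proved that it is subdiffusive in two dimensions, and Kozma and Nachmias \cite{KN} found its exponents in high dimensions. A route to scaling limits in a low-dimensional critical medium was given by Barlow, Croydon and Kumagai \cite{BCK}. They proved that the planar uniform spanning tree is tight as a measured metric space embedded into $\bR^2$, and deduced that the walk on it has subsequential limits. Uniqueness of the limit came later \cite{HS,LV}, and spanning trees in three and four dimensions are treated in \cite{ACHS,Liu}. Croydon \cite{Cr} extended the method from trees to graphs whose effective resistance metrics converge.

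Percolation clusters contain cycles, and the difficulty is to control their resistance. Above six dimensions the cycles are expected to be microscopic, and the cluster can be compared with a tree; see \cite{BCF}. In the plane, \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently proved convergence of the walk, using planar topology and conformal loop ensembles. Neither approach applies in dimensions three to five. As far as we know, no scaling limit of the walk, even along a subsequence, has been obtained there for any critical percolation model. In this paper we obtain such limits for the level sets of the Gaussian free field on the cable graph.

Let us describe the model. Throughout, $d\in\{3,4,5\}$ and
\[
\gamma:=\frac{d-2}2,\qquad d_f:=\frac{d+2}2=d-\gamma .
\]
The cable graph is the union of the unit segments joining neighbours in $\bZ^d$. Let $G$ be the Green function of the form $\sE(f,f)=\int|f'|^2$ on it, and let $\varphi$ be the continuous centred Gaussian field with covariance $G$, with law $\bP$. The \emph{clusters} are the components of $\{\varphi\ne0\}$. We write $\sC(x)$ for the cluster of $x$, and $\lr$ for connection within a cluster. A cluster defines a subgraph of $\bZ^d$, made of the vertices and the whole edges that it contains.

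Lupu \cite{Lu} showed that this model is critical. Its one-arm exponent is $\gamma$ \cite{DW,CD1,DPR1}, and its cut edges have dimension $\gamma$ \cite{CD3}. Scaling limits of the clusters as subsets of $\bR^d$ are studied in \cite{CD4,DPR2}, and exponents for the walk were found in \cite{GN} for $d>20$. Let $Q(z,r)$ be the closed $\ell^\infty$-ball in the cable graph, and $Q(r):=Q(0,r)$. By \cite{CD2}, the law of $\sC(0)$ given $\{0\lr\partial Q(n)\}$ converges locally as $n\to\infty$. The limit is the \emph{incipient infinite cluster} (IIC). We denote this graph by $\sI$, and its law by $\IP$.

Write $R_\sI$ for the effective resistance on $\sI$ with unit conductances, $\mu_\sI$ for the measure giving each vertex its degree, and $\psi_\sI:\sI\to\bR^d$ for the inclusion. We use the spatial Gromov--Hausdorff-vague topology of \cite{BCK,Cr}, which is recalled in Section \ref{s:tight}.

\begin{thm}\label{main1}
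There is a deterministic function $\lambda:\mathbb N\to[1,\infty)$ satisfying
\begin{equation}\label{e:lam}
(r/s)^{\gamma/4}\le\lambda(r)/\lambda(s)\le C(r/s)^C,\qquad s\le r,
\end{equation}
such that the laws $\IP_r$ of $(\sI,\lambda(r)^{-1}R_\sI,r^{-d_f}\mu_\sI,r^{-1}\psi_\sI,0)$, $r\ge1$, are tight. Under any subsequential limit, $(F,R_F,\mu_F,\psi_F,o)$ almost surely has the following properties:
\begin{enumerate}
\item[(a)] $F$ is connected and unbounded, and $R_F$ is the resistance metric of a regular resistance form;
\item[(b)] $\mu_F$ is locally finite and has full support;
\item[(c)] $\psi_F$ is continuous, and is not constant on any connected set with more than one point.
\end{enumerate}
Apart from the reference to a resistance form, the same holds for the graph distance on $\sI$, with a different function $\lambda$.
\end{thm}

The theorem is a consequence of a uniform comparison between resistance and Euclidean geometry. As in \cite{BCK}, we use a version of Schramm's metric: $d^S(v,w)$ is the least $\ell^\infty$-diameter of a path from $v$ to $w$ in the cluster. Let $\Gamma(v,r)$ be the component of $v$ in $\sC(v)\cap Q(v,r)$, and let $|\cdot|$ count vertices.

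\begin{thm}\label{main2}
Fix $M\ge1$ and $b>0$, and let $v$ range over $\Gamma(0,Mr)$ and $w$ over $\sI$. Then:
\begin{enumerate}
\item[(a)] $\lim_{\delta\to0}\limsup_{r\to\infty}\IP\big(\exists v,w:\ d^S(v,w)\le\delta r,\ R_\sI(v,w)\ge b\lambda(r)\big)=0$;
\item[(b)] $\lim_{\delta\to0}\limsup_{r\to\infty}\IP\big(\exists v,w:\ R_\sI(v,w)\le\delta\lambda(r),\ d^S(v,w)\ge br\big)=0$;
\item[(c)] the variables $\lambda(r)^{-1}R_\sI(0,\partial Q(r))$, $r^{-d_f}|\Gamma(0,r)|$ and $r^{-d_f}\min_v|\Gamma(v,br)|$ are tight in $(0,\infty)$.
\end{enumerate}
The same holds for the graph distance.
\end{thm}

In particular, $\lambda(r)$ is comparable to the median of $R_\sI(0,\partial Q(r))$.

We next turn to the simple random walk $X^\sI$ on $\sI$, started from $0$. Its quenched law is $P_0^\sI$, and its annealed law is $\int P^\sI_0(\cdot)\,d\IP$. Let $\tau_r$ be its hitting time of $\partial Q(r)$, and put $T(r):=\lceil\lambda(r)r^{d_f}\rceil$.

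\begin{thm}\label{main3}
\textup{(a)} The annealed laws of the linearly interpolated processes $(r^{-1}X^\sI_{tT(r)})_{t\ge0}$ are tight in $C(\bR_+,\bR^d)$. If $\IP_{r_i}$ converges, then along $(r_i)$ they converge to the annealed law of $\psi_F(X^F)$. Here $X^F$ is the $\mu_F$-symmetric diffusion associated with $R_F$, started from $o$. It has a jointly continuous transition density.

\textup{(b)} The variables $\tau_r/T(r)$ and $r^{d_f}P_0^\sI(X^\sI_{2T(r)}=0)$ are tight in $(0,\infty)$.
\end{thm}

\begin{rem}
By part (b), the limiting processes leave the origin immediately and exit every bounded set. We do not prove that the limit is unique, nor that $\lambda$ is asymptotically a power of $r$.
\end{rem}

On a spanning tree, resistances are lengths of loop-erased walks, whose order of magnitude is known. No such description is available here. We define $\lambda$ from a quantile of the \emph{largest} resistance in a box, so that upper bounds follow by chaining. Quantile normalisations are familiar from planar random geometry; see \cite{AMY,DMMY}. The main task is to show that the \emph{smallest} resistance across an annulus has the same order.

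We first build finite clusters of high resistance with two accessible ends, which we call beads. A bead can be attached wherever an independent Brownian motion first approaches a cluster. Counting the ways of doing this shows that points reached at low resistance carry little harmonic measure (Proposition \ref{p:harm}). On the other hand, an exploration of a cluster cannot cross an annulus without acquiring capacity (Lemma \ref{l:expl}). Applied to an exploration of the low-resistance points, these two facts show that it does not cross.

The paper is organised as follows. Section \ref{s:est} proves volume and capacity estimates that hold for all clusters at once. Sections \ref{s:up} and \ref{s:low} contain the upper and lower resistance bounds. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{s:tight}, and Theorem \ref{main3} in Section \ref{s:srw}.

Constants $c,C\in(0,\infty)$ depend only on $d$ and on any displayed subscript, and may change from line to line. Cubes are centred at vertices, and we suppress the rounding of radii. Diameters and neighbourhoods refer to the $\ell^\infty$-norm, while $\dist$ and the balls $B(z,r)$ are Euclidean.

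\section{Cluster estimates}\label{s:est}

Brownian motion always means Brownian motion on the cable graph, and $G_K$ is its Green function when killed on $K$. We use the following standard facts freely; see \cite{LL}. We have $G(x,y)\asymp(1+|x-y|)^{-2\gamma}$ and $\capa Q(r)\asymp r^{2\gamma}$, and the elliptic Harnack inequality holds. If $K\subset Q(r)$, then Brownian motion started in $Q(r)$ hits $K$ before leaving $Q((1+\delta)r)$ with probability at least $c_\delta r^{-2\gamma}\capa K$.

By \cite{Lu}, $\varphi^2/2$ is the occupation field of a Poisson process of Brownian loops, the \emph{loop soup}. The clusters are the clusters of loops, and are bounded. Given $|\varphi|$, their signs are independent and uniform, and $\bP(x\lr y)\le CG(x,y)$. The loops that avoid $K$ give the field killed on $K$, so killing decreases $|\varphi|$ and the clusters. Given the clusters that meet a fixed compact set, the remaining loops form a soup killed on that set and those clusters.

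The only critical estimate that we take from the literature is \cite[Theorems 1.1 and 1.2]{CD1}:
\begin{equation}\label{e:cross}
\bP(0\lr\partial Q(r))\le Cr^{-\gamma},\qquad \bP(Q(s)\lr\partial Q(r))\asymp(s/r)^\gamma\quad(1\le s\le r).
\end{equation}
Covering by small cubes and using the FKG inequality for the soup, we obtain, for $M,\eta>0$ and large $r$,
\begin{equation}\label{e:small}
\bP\big(\text{all clusters meeting $Q(Mr)$ have diameter at most }\eta r\big)\ge c_{M,\eta}.
\end{equation}
Say that $v$ has an \emph{$r$-arm} if $v\lr\partial Q(v,r)$, and let $\sA(r)$ be the set of vertices of $Q(r)$ with an $r$-arm. Given $\varphi_0^2=u$, the loops through $0$ consist of a Poisson family of excursions with intensity proportional to $u$. The conditional probability of an arm is therefore increasing and concave in $u$. Comparing it with its value at $u=1$ gives
\begin{equation}\label{e:warm}
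\bE[1+\varphi_0^2;\,0\lr\partial Q(r)]\le Cr^{-\gamma},\qquad \bP(|\varphi_0|<\eps,\ 0\lr\partial Q(r))\le C\eps r^{-\gamma}.
\end{equation}
Put $\nu(U):=\sum_{v\in U\cap\bZ^d}|\varphi_v|$. Summing over clusters, $\Sigma_r:=\sum_{\sC}\nu(\sC\cap Q(r))^2$ is the conditional second moment of $\sum_{v\in Q(r)\cap\bZ^d}\varphi_v$ given $|\varphi|$. Hence
\begin{equation}\label{e:Sigma}
\bE[\Sigma_r^2]\le Cr^{4d_f}.
\end{equation}

\subsection*{Explorations}
A random compact set $K$ with finitely many components is a \emph{stopping set} if, for each open $O$, the event $\{K\subset O\}$ is determined by $\varphi|_O$. Given the associated $\sigma$-field $\sF_K$, the field is Gaussian with covariance $G_K$ and mean $h_K$, the harmonic extension of $\varphi|_K$ vanishing at infinity \cite[Section 3]{Lu}. So if $K\subset K'$ are stopping sets and $f$ is a finitely supported $\sF_K$-measurable function, then
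\begin{equation}\label{e:mart}
\bE\big[\exp\big\{\langle h_{K'}-h_K,f\rangle-\tfrac12\langle f,(G_K-G_{K'})f\rangle\big\}\,\big|\,\sF_K\big]=1 .
\end{equation}
This is the exploration martingale of \cite{LW,DW}.

When we explore $\sC(x)$ we assume, by symmetry, that $\varphi_x>0$. A \emph{partial cluster} is a stopping set that is the closure of a connected subset of $\sC(x)$ containing $x$. For such a set $h_K\ge0$. An example is $\sC(x)$ \emph{stopped at} a cube $Q$, by which we mean the closure of the component of $x$ in $\sC(x)\setminus Q$. If $K\subset K'$ are partial clusters avoiding the interior of $Q(z,r)$, then $(G_K-G_{K'})(z,z)\le Cr^{-2\gamma}$. Writing $u=r^\gamma h_K(z)$ and $u'=r^\gamma h_{K'}(z)$, we get from \eqref{e:mart} that
\begin{equation}\label{e:sinh}
\bE[u'\mid\sF_K]=u,\qquad \bE[\sinh u'\mid\sF_K]\le C\sinh u .
\end{equation}

We begin with a bound on connection probabilities that is linear in the boundary values. The idea of first exploring negative clusters is taken from \cite{CD1}.

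\begin{lem}\label{l:lin}
Let $K$ be a compact set with finitely many components, avoiding the interior of $Q(z,4s)$. Let $\varphi$ be the field with given nonnegative values on $K$, and let $h$ be its mean. The probability that a path in $\{\varphi>0\}$ joins $K$ to $Q(z,s)$ is at most $C_1s^\gamma h(z)$.
\end{lem}

\begin{proof}
Put $Q=Q(z,s)$ and $Q'=Q(z,2s)$. Let $Z$ be the union of $K$, $Q$ and the closures of the components of $\{\varphi<0\}$ that meet $Q$. This is a stopping set, and $\varphi\ge0$ on its boundary. Let $g$ be harmonic off $Z$, equal to $\varphi$ on $Q$, and zero on $Z\setminus Q$ and at infinity. Write $\partial g(a)$ for the sum of the outward derivatives of $g$ at a boundary point $a$. By the formula of Lupu and Werner \cite[Equation (18)]{LW}, the probability of a connection given $\sF_Z$ is $1-e^{-2I}$, where $I=\sum_{a\in\partial K}\varphi_a\,\partial g(a)$.

Off $K\cup Q'$ the function $g$ is subharmonic, so it lies below the harmonic function with the same boundary values. Both vanish on $K$. Green's identity therefore gives
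\[
I\le\sum_{y\in\partial Q'}g(y)\,\partial h^*(y),
\]
where $h^*$ is harmonic off $K\cup Q'$, equals $\varphi$ on $K$, and vanishes on $Q'$. The function $h^*$ is deterministic, and $h^*\le h\le Ch(z)$ on $Q(z,3s)$. Thus $\sum_y\partial h^*(y)\le Cs^{2\gamma}h(z)$.

For $y\in\partial Q'$ we have
\[
\bE g(y)\le\bE[h_Z(y);y\notin Z]=h(y)+\bE[|\varphi_y|;y\in Z].
\]
If $y\in Z$, then $y$ has a negative $s$-arm for the killed field $\varphi-h\le\varphi$. By \eqref{e:warm}, the last expectation is at most $Cs^{-\gamma}$. So the probability is at most $Cu(1+u)$ with $u=s^\gamma h(z)$. It is also at most $1$, and the lemma follows.
\end{proof}

The next lemma and its corollary also hold, with the same proofs, for the field killed on a compact set that avoids $Q(z,4r)$.

\begin{lem}\label{l:expl}
Let $N=8^n\ge64$ and $r\ge N^3$. Let $K_0$ be a partial cluster of $x$ avoiding the interior of $Q(z,r)$. For every $k$, the following hold on $\{r^\gamma h_{K_0}(z)\le N^{\gamma/2}\}$.
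\begin{enumerate}
\item[(a)] Let $K_0\subset K_1\subset\cdots$ be partial clusters, with each point of $K_{i+1}$ within $r/N^3$ of $K_i$, and let $K_\infty$ be their union. Then
\[
\bP\big(K_\infty\text{ meets }Q(z,r/2),\ \capa(K_\infty\cap Q(z,2r/3))\le N^{-6\gamma}r^{2\gamma}\,\big|\,\sF_{K_0}\big)\le C_kN^{-k}.
\]
\item[(b)] $\bP\big(\sC(x)\text{ meets }Q(z,r/4),\ \nu(\sC(x))\le(r/N^2)^{d_f}\,\big|\,\sF_{K_0}\big)\le C_kN^{-k}$.
\end{enumerate}
\end{lem}

\begin{proof}
We condition on $\sF_{K_0}$, and may assume that $N$ is large in terms of $k$. For (b), let $K_i$ consist of the points reached from $K_0$ by paths of length at most $i$ in $\sC(x)$, together with their limit points.

Put $\rho_j=8^{-j}r$. Let $y$ range over a $\rho_{2n}$-net of $Q(z,r/2)$ with at most $CN^{2d}$ points. For $n\le j\le2n$, let $\tau=\tau(y,j)$ be the first $i$ for which $K_i$ meets $Q(y,2\rho_j)$. Then $K_\tau$ avoids $Q(y,\rho_j)$. Call $(y,j)$ \emph{high} if $\tau<\infty$ and $h_{K_\tau}(y)\ge\eta\rho_j^{-\gamma}$. If $(y,j)$ is not high, then by Lemma \ref{l:lin} the event $\{\tau(y,j+1)<\infty\}$ has probability at most $C_1\eta$ given $\sF_{K_\tau}$. Choose $\eta=\eta(k)$ so that $N^{2d}(C_1\eta)^n\le N^{-k}$. Outside an event of probability $CN^{-k}$,
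\begin{equation}\label{e:high}
\text{each point of $K_\infty\cap Q(z,r/2)$ is within $r/N^2$ of $y$ for some high $(y,j)$.}
\end{equation}

(a) Let $(y,j)$ be high, and write $\rho=\rho_j\in[r/N^2,r/N]$. Since $h_{K_0}(y)\le CN^{\gamma/2}r^{-\gamma}$, we have $h_{K_\tau}(y)-h_{K_0}(y)\ge\eta\rho^{-\gamma}/2$. If the capacity bound in (a) holds, then
\[
(G_{K_0}-G_{K_\tau})(y,y)\le C\rho^{-4\gamma}N^{-6\gamma}r^{2\gamma}+Cr^{-2\gamma}\le C\rho^{-2\gamma}N^{-2\gamma}.
\]
By \eqref{e:mart}, these two inequalities hold together with probability at most $\exp(-c\eta^2N^{2\gamma})$. Now sum over $(y,j)$.

(b) Select high pairs greedily, in the order of their times $\tau$, keeping the centres at least $r/\sqrt N$ apart. Stop when $m=\lfloor\sqrt N/100\rfloor$ have been selected. If $\sC(x)$ meets $Q(z,r/4)$ and \eqref{e:high} holds, then $m$ pairs are selected.

If the $l$th pair has centre $y$, radius $\rho$ and time $\tau_l$, let $f_l$ be $\rho^{-d_f}$ times the indicator of the vertices of $Q(y,\rho/2)$. Then $\langle h_{K_{\tau_l}},f_l\rangle\ge c\eta$. Also $\langle f_l,Gf_l\rangle\le C$, and $\langle f_l,Gf_{l'}\rangle\le CN^{-\gamma}$ for $l\ne l'$. As $\gamma\ge1/2$, the sum $f$ of all the $f_l$ satisfies $\langle f,Gf\rangle\le Cm$.

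Apply \eqref{e:mart} between successive selection times, with test function $-\alpha(f_1+\dots+f_l)$, ending at the closure of $\sC(x)$. The kernels $G_K-G_{K'}$ are nonnegative, so the variance terms add up to at most $\alpha^2\langle f,Gf\rangle$. Hence
\[
\bE\exp\Big\{-\alpha\sum_l\langle\varphi1_{\sC(x)}-h_{K_{\tau_l}},f_l\rangle\Big\}\le e^{C\alpha^2m}.
\]
Take $\alpha$ to be a small multiple of $\eta$. The probability that $m$ pairs are selected and $\langle\varphi1_{\sC(x)},f\rangle\le1$ is then at most $e^{-c\eta^2m}$. Since $f\le(r/N^2)^{-d_f}$, this proves (b).
\end{proof}

\begin{cor}\label{c:root}
Let $x\notin Q(z,4r)$. Condition on $\varphi_x>0$, and put $u=r^\gamma h_{\{x\}}(z)$.
\begin{enumerate}
\item[(a)] With $N,r$ as above, the probability that $\sC(x)$ meets $Q(z,r/4)$, and that either $\nu(\sC(x))\le(r/N^2)^{d_f}$ or $\capa(\sC(x)\cap Q(z,r))\le N^{-6\gamma}r^{2\gamma}$, is at most $C_kN^{-k}\sinh u$.
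\item[(b)] If $u\le1$ and $r\ge C$, then $\capa(\sC(x)\cap Q(z,r))\ge cr^{2\gamma}$ with probability at least $cu$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $K_0$ be $\sC(x)$ stopped at $Q(z,r)$. It reaches this cube with probability at most $C_1u$. By \eqref{e:sinh}, $r^\gamma h_{K_0}(z)>N^{\gamma/2}$ with probability at most $C\sinh u/\sinh N^{\gamma/2}$. So (a) follows from Lemma \ref{l:expl}.

For (b), stop the cluster at $Q(z,r/4)$ instead. The harmonic extension at $z$ vanishes unless this cube is reached. By \eqref{e:sinh} and the second moment method, it is reached with probability at least $cu$. Now apply (a) with $N$ a large constant.
\end{proof}

\subsection*{Uniform estimates}
To pass from whole clusters to their local pieces, we use the following decoupling and isolation bounds.

\begin{lem}\label{l:dec}
There are integers $L_0$ and $L\ge4L_0$ such that the following hold for all $r\ge1$.
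\begin{enumerate}
\item[(a)] If $E_1$ depends on the field in $Q(r)$, and $E_2$ on the field off $Q(L_0r)$, then $\bP(E_1\cap E_2)\le(\bP(E_1)\bP(E_2))^{2/3}$.
\item[(b)] Suppose that, for each value of the field on $Q(2r)$, the event $E$ is decreasing in the rest of the field. Then, with probability at least $\bP(E)^2/4$, $E$ occurs and no path in $\{\varphi>0\}$ joins $Q(2r)$ to $\partial Q(Lr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be the conditional mean of $\varphi$ given the field off $Q(L_0r)$. Let $\chi$ be a $C/r$-Lipschitz cutoff, equal to $1$ on $Q(r)$ and supported in $Q(2r)$. For $f$ finitely supported in $Q(r)$,
\[
\langle h,f\rangle^2=\sE(Gf,\chi h)^2\le\langle f,Gf\rangle\,\sE(\chi h,\chi h).
\]
As $h$ is harmonic, $\sE(\chi h,\chi h)=\int h^2|\chi'|^2$, which has mean at most $CL_0^{-2\gamma}$. So for large $L_0$, the Gaussian spaces spanned by the field in $Q(r)$ and off $Q(L_0r)$ have maximal correlation at most $1/2$. Hypercontractivity and its reverse \cite{Ne,Bo} then give
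\[
\|g_1\|_{1/2}\|g_2\|_{1/2}\le\bE[g_1g_2]\le\|g_1\|_{3/2}\|g_2\|_{3/2}
\]
for nonnegative functions $g_1,g_2$ of the respective fields. The upper bound is (a).

For (b), let $W$ be the event that no positive path crosses $Q(Lr)\setminus Q(2L_0r)$. By \eqref{e:cross}, $\bP(W)\ge1/2$ for large $L$. Let $g_1$ be the probability of $E$ given the field on $Q(2r)$. The conditional field has nonnegative covariances, so it satisfies the FKG inequality. Thus $\bP(E\cap W)\ge\bE[g_11_W]\ge\bP(E)^2\bP(W)^2$.
\end{proof}

The constant $L$ is fixed from now on. Let $n(z,r)$ be the number of components of $\{\varphi\ne0\}\cap Q(z,Lr)$ that contain a path from $Q(z,r)$ to $\partial Q(z,2r)$. Related estimates on volumes and capacities of clusters appear in \cite{DPR2}.

\begin{propn}\label{p:unif}
\begin{enumerate}
\item[(a)] $\bP(n(z,r)\ge j)\le Ce^{-cj}$.
\item[(b)] For all $k$ and $\eps>0$, $\bP(\exists v\in\sA(r):\capa\Gamma(v,r)\le\eps r^{2\gamma})\le C_k\eps^k$.
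\item[(c)] $\lim_{\eps\to0}\limsup_{r\to\infty}\bP\big(\exists v\in\sA(r):\nu(\Gamma(v,r))\wedge|\Gamma(v,r)|\le\eps r^{d_f}\big)=0$.
\item[(d)] For every event $E$, $\bE[|\sA(r)|;E]\le Cr^{d_f}\bP(E)^{1/4}$.
\end{enumerate}
\end{propn}

\begin{proof}
We may assume that $r$ is large.

(a) Reveal the clusters meeting $Q(r)$ one at a time. Each time one of them reaches $\partial Q(2r)$, the conditional probability that a further one does so is at most $1-c$, by \eqref{e:small}. So the number of such clusters has an exponential tail. Lemma \ref{l:dec}(b) applies to the event that $n(0,r)$ counts at least $j$ positive components, and on the resulting event these are $j$ distinct clusters. This proves (a).

(b), (c) Call a set \emph{$\eps$-thin} if its $\nu$-mass is at most $\eps r^{d_f}$ or its capacity is at most $\eps r^{2\gamma}$. Since a vertex has positive capacity, we need only consider $\eps\ge r^{-d}$. Apply Corollary \ref{c:root}(a), with $N\asymp\eps^{-1/(10d)}$, to boundedly many cubes covering $\partial Q(x,r/2)$. This gives
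\[
\bE[1+|\varphi_x|;\ x\text{ has an $(r/2)$-arm},\ \sC(x)\text{ is $\eps$-thin}]\le C_k\eps^kr^{-\gamma}.
\]
Consider the clusters contained in $Q(Lr)$ with diameter at least $r$, and sum the last bound over $x\in Q(Lr)$. For $\eps'\ge r^{-d}$, the expected number of these clusters that are $2\eps'$-thin and have mass at least $\eps'r^{d_f}$ is at most $C_k(\eps')^{k-1}$. The expected number with mass at most $r^{d_f-d}$ is at most $C_kr^{d-dk}$. Summing over dyadic $\eps'\le\eps$, the probability that one of them is $\eps$-thin is at most $C_k\eps^{k-1}$.

Now let $E$ be the event that some $\eps$-thin component of $\{\varphi>0\}\cap Q(Lr)$ contains a path from $Q(r)$ to $\partial Q(2r)$. Subsets of thin sets are thin, so Lemma \ref{l:dec}(b) applies and gives $\bP(E)^2\le C_k\eps^{k-1}$. If $v\in Q(r)$ has a $2Lr$-arm, then its component in $Q(Lr)$ contains such a path and lies in $\Gamma(v,2Lr)$. A covering argument now gives (b), and the bound on $\nu$ in (c).

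For the bound on $|\Gamma|$, use $|\Gamma|\ge\nu(\Gamma)^2/\sum_{w\in\Gamma\cap\bZ^d}\varphi_w^2$. The denominator is at most the sum of $\varphi_w^2$ over all vertices of $Q(2r)$ with an $(r/2)$-arm. By \eqref{e:warm}, this has mean at most $Cr^{d_f}$.

(d) By \eqref{e:warm}, the vertices with $|\varphi_v|<\eps$ contribute at most $C\eps r^{d_f}$. The others number at most $\eps^{-1}(n^*\Sigma_r)^{1/2}$, where $n^*$ is the number of clusters meeting $\sA(r)$. By (a) and \eqref{e:Sigma}, they contribute at most $C\eps^{-1}r^{d_f}\bP(E)^{1/2}$. Take $\eps=\bP(E)^{1/4}$.
\end{proof}

We will use (a) in the following form. If $r/s$ is bounded, then the vertices of $Q(r)$ with an $s$-arm are covered by a tight number of connected subsets of $\{\varphi\ne0\}$ of diameter at most $s$.

\section{Upper resistance estimates}\label{s:up}

Write $R$ for the effective resistance in the graph formed by the clusters, and $R_U$ for the resistance using only edges contained in $U$. Sets appearing as arguments of $R$ are shorted. We need the triangle inequality, Rayleigh monotonicity, the bound $R(\bigcup_iA_i,A')^{-1}\le\sum_iR(A_i,A')^{-1}$, and the following lemma. All of these also hold for the graph distance, and so \emph{the arguments of Sections \ref{s:up}--\ref{s:tight} apply equally to the graph distance}.

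\begin{lem}\label{l:el}
The following hold in any network.
\begin{enumerate}
\item[(a)] Suppose that $R(A,v_i)\ge t$ for $i\le n$, and that each point of $U$ is within resistance $t/4$ of some $v_i$. Then $R(A,U)\ge t/(4n)$.
\item[(b)] Suppose that $R(x_1,x_2)\ge t$, and that each point of $W_i$ is within resistance $t/16$ of $x_i$. Then $R(W_1,W_2)\ge t/4$.
\item[(c)] Let $\beta_i$ be disjoint subgraphs. If each path from $A$ to $v$ contains, for every $i$, a subpath in $\beta_i$ from $W_i$ to $W_i'$, then $R(A,v)\ge\sum_iR_{\beta_i}(W_i,W_i')$.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $|f(x)-f(y)|^2\le R(x,y)\sE(f,f)$. For (a), let $f_i$ be the potential equal to $0$ on $A$ and $1$ at $v_i$. Then $1\wedge2\max_if_i$ equals $1$ on $U$ and has energy at most $4n/t$. For (b), the unit potential between $x_1$ and $x_2$ is within $1/4$ of its value at $x_i$ on $W_i$. For (c), let $f_i$ be the unit potential in $\beta_i$ between $W_i$ and $W_i'$. Use the edge lengths $R_{\beta_i}(W_i,W_i')|\nabla f_i|$ in the extremal length formula for resistance.
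\end{proof}

Let $X(z,r)$ be the maximum of $R_{Q(z,Lr)}(x,y)$ over pairs of vertices that are connected within $Q(z,r)$. Fix
\[
a:=\gamma/4,\qquad\theta:=\gamma/10,\qquad p:=100d/\gamma .
\]
For a large constant $t_0$, chosen in the next proof, define
\[
m(r):=\inf\{t\ge1:\bP(X(0,r)>t)\le t_0^{-p}\},\qquad\lambda(r):=\max_{1\le s\le r}(r/s)^am(s).
\]
The lower bound in \eqref{e:lam} is then immediate. We call $s$ a \emph{record} if $\lambda(s)=m(s)$. Any $s$ attaining the maximum in the definition of $\lambda(r)$ is a record.

\begin{propn}\label{p:up}
For all $r,t\ge1$ we have $\bP(X(0,r)>t\lambda(r))\le t^{-p}$. Moreover $\lambda(2r)\le C\lambda(r)$.
\end{propn}

\begin{proof}
Let $s\le r/2$ be a multiple of $L$, and let $z$ range over $(s/L)\bZ^d\cap Q(2r)$. We claim that
\begin{equation}\label{e:chain}
X(0,r)\le\sum_z(n(z,s/L)+1)X(z,s).
\end{equation}
Follow a simple path in $Q(r)$. From the current vertex $x$, choose $z$ with $x\in Q(z,s/L)$, and move to the last vertex of the path that is connected to $x$ within $Q(z,s)$. This costs at most $X(z,s)$. No pair consisting of a cube and a component is used twice. Except at the final step, the component is counted by $n(z,s/L)$. This proves \eqref{e:chain}.

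We prove the tail bound by induction on $r$. For $t\le t_0$ it follows from the definition of $m$. For $t>t_0$, put $J=t^{1/(20d)}$. If $r\le2LJ$, then $X(0,r)\le(2r+1)^d\le t$. Otherwise choose $s\in[r/(2J),r/J]$, and consider three events:
\begin{enumerate}
\item[(i)] $n(z,s/L)+1>J^{a/4}$ for some $z$;
\item[(ii)] $X(z,s)>tJ^{a/2}\lambda(s)$ for some $z$;
\item[(iii)] $X(z,s)>t^{9/10}\lambda(s)$ for two points $z$ more than $2L_0Ls$ apart.
\end{enumerate}
If none of them occurs and $t_0$ is large, then \eqref{e:chain} gives
\[
X(0,r)\le CJ^{a/4}\big(tJ^{a/2}+J^dt^{9/10}\big)\lambda(s)\le tJ^a\lambda(s)\le t\lambda(r).
\]
By Proposition \ref{p:unif}(a), the induction hypothesis and Lemma \ref{l:dec}(a), their total probability is at most
\[
CJ^de^{-cJ^{a/4}}+CJ^{d-ap/2}t^{-p}+CJ^{2d}t^{-6p/5}.
\]
This is at most $t^{-p}$ if $t_0$ is large.

Finally, \eqref{e:chain} with $s$ close to $r/2$ now gives $m(r)\le C\lambda(r/2)$. This implies that $\lambda(2r)\le C\lambda(r)$.
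\end{proof}

This completes the proof of \eqref{e:lam}. Let $X^*(r,s)$ be the maximum over $v\in Q(r)$ of the diameter of $\Gamma(v,s)$ in the resistance metric of $\Gamma(v,3Ls)$. Covering $Q(r)$ by cubes, we obtain
\begin{equation}\label{e:Xstar}
\bP(X^*(r,s)>t\lambda(s))\le C(r/s)^dt^{-p},\qquad s\le r .
\end{equation}

\section{Lower resistance estimates}\label{s:low}

Fix constants $\eta_0\ge10\eta_1\ge1000\eta_2>0$ and $\kappa>0$, to be chosen below. A \emph{$\Lambda$-bead} at scale $s$ is a cluster $\beta$ having two vertices $b_1,b_2$, with $|b_1-b_2|_\infty\ge\eta_0s$, such that the following hold with $W_i=Q(b_i,\eta_1s)$:
\begin{enumerate}
\item[(B1)] each point of $\beta$ within $3\eta_2s$ of the line through $b_1$ and $b_2$ lies in $W_1\cup W_2$;
\item[(B2)] $\capa(\beta\cap Q(b_i,\eta_2s))\ge\kappa s^{2\gamma}$ for $i=1,2$;
\item[(B3)] $R_\beta(W_1,W_2)\ge\Lambda$.
\end{enumerate}
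We call $(s,\Lambda)$ \emph{admissible} if $s\ge s_0$, a large constant, and either $\Lambda=s^{-2d}$, or $s$ is a record and $\Lambda=\lambda(s)/16$. The first case serves only to show that large records exist.

\begin{lem}\label{l:bead}
The constants can be chosen so that, for each admissible $(s,\Lambda)$, the cube $Q(2Ls)$ contains a $\Lambda$-bead at scale $s$ with probability at least $c$.
\end{lem}

\begin{proof}
Let $\bP_{xy}$ be the law of the occupation field of a loop soup together with an independent Brownian path $\omega$ from $x$, conditioned to hit $y$ and stopped at its last visit there. Dynkin's isomorphism \cite{MR} and the independence of the signs give, for events $H$ depending on $|\varphi|$,
\begin{equation}\label{e:dynkin}
\bE[|\varphi_x\varphi_y|;\,x\lr y,\,H]=G(x,y)\,\bP_{xy}(H).
\end{equation}
This description of connected configurations is developed in \cite{W}. For a family $H=(H_{xy})$, let $\mathsf w(H)$ be $s^{-2d_f}$ times the sum of \eqref{e:dynkin} over vertices $x,y\in Q(Ls)$. The weight $\mathsf w$ is bounded. By \eqref{e:Sigma}, $\mathsf w(H)\le C\bP(H)^{1/2}$ if $H$ does not depend on $x,y$.

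Suppose that $s$ is a record, and write $\lambda=\lambda(s)$. Then $\bP(X(0,s)>\lambda/2)>t_0^{-p}$. Lemma \ref{l:dec}(b) applies to the event that this inequality is realised in $\{\varphi>0\}$. So, with probability at least $c_0>0$, some cluster contained in $Q(Ls)$ has vertices $x_0,y_0$ with $R(x_0,y_0)>\lambda/2$.

By \eqref{e:Xstar} and \eqref{e:lam}, we can fix $\eta$ so that $X^*(Ls,\eta s)\le\lambda/100$ outside an event of probability $c_0/4$. Then $x_0$ and $y_0$ have $\eta s$-arms. By Proposition \ref{p:unif}(c), outside a further event of probability $c_0/4$, both $\Gamma(x_0,\eta s)$ and $\Gamma(y_0,\eta s)$ have $\nu$-mass at least $cs^{d_f}$. Summing over $x$ and $y$ in these two sets gives $\mathsf w(H)\ge c_1>0$. Here $H_{xy}$ is the event that $\sC(x)\subset Q(Ls)$, that $R(x,y)\ge\lambda/4$, and that $\Gamma(x,\eta s)$ and $\Gamma(y,\eta s)$ have resistance diameter at most $\lambda/100$.

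Put $b_1=x$ and $b_2=y$. We choose $\eta_0,\eta_1,\eta_2$ in turn, so that each of the following three requirements removes weight at most $c_1/4$.

First, we require $|x-y|_\infty\ge\eta_0s$. This removes weight at most $C\eta_0^2$.

Second, we require that no cluster of the soup joins $W_1$ to $\partial Q(x,\sqrt{\eta_1}s)$, and that $\omega$ does not return to $Q(x,\sqrt{\eta_1}s)$ after leaving $Q(x,\eta s)$. We require the same at $y$ for the reversed path. By \eqref{e:cross} and the Green function bounds, the $\bP_{xy}$-probability of failure tends to $0$ with $\eta_1$. Under this requirement $\sC(x)\cap W_i\subset\Gamma(b_i,\eta s)$, so Lemma \ref{l:el}(b) gives (B3).

Third, we require that, outside the cubes $Q(b_i,\eta_1s/2)$, the path $\omega$ stays at least $4\eta_2s$ away from the line through $x$ and $y$. The $4\eta_2s$-neighbourhood of a segment of length $Cs$ has capacity at most $Cs^{2\gamma}/\log(1/\eta_2)$, since $d\ge3$. So the weight removed tends to $0$ with $\eta_2$.

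Thus the event that (B3) holds, $\omega\subset Q(Ls)$, and $\omega$ satisfies the third requirement has weight at least $c_1/4$. The same is true when $\Lambda=s^{-2d}$, after decreasing $c_1$. Indeed, (B3) is then automatic, and $\omega\subset Q(Ls)$ with probability at least $c$ when $x,y\in Q(s)$.

Given $\omega$, the event (B3) is decreasing in the soup. By the FKG inequality and \eqref{e:small}, we may also require that all clusters of the soup meeting $Q(Ls)$ have diameter at most $\eta_2s$, and retain weight $c_2>0$. Then $\sC(x)\subset Q(2Ls)$, and (B1) holds. By Proposition \ref{p:unif}(b), failure of (B2) has weight at most $c_2/2$ when $\kappa$ is small. So the event that a bead exists has weight at least $c_2/2$, and hence probability at least $c$.
\end{proof}

We come to the main estimate. Let $(s,\Lambda)$ be admissible, let $D=1000dLs$, and let $r=Js$, where $J$ exceeds a large constant. Fix a vertex $x\in Q(4r)\setminus Q(2r)$. Write $\sC=\sC(x)$, and let $A$ be $\sC$ stopped at $Q(r)$. Let $V$ be a set of vertices of $\sC$, determined by $\sC$, such that
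\[
R(A,v)\le t\qquad\text{for all }v\in V,
\]
where $t$ is deterministic. Run an independent Brownian motion $S$ from a vertex $y$ until the first time $\sigma$ at which it is at a vertex within distance $D$ of $V$. Let $\pi(y)$ be the probability, given $\sC$, that
\begin{equation}\label{e:pi}
\dist(y,V)\ge2D,\quad S[0,\sigma]\cap\sC=\varnothing,\quad S_\sigma\in Q(9r/10),\quad\dist(S_\sigma,\sC)\ge0.9D .
\end{equation}
Finally, call $\sC$ \emph{thick} if $\capa\Gamma(v,s)\ge J^{-\theta}s^{2\gamma}$ for all vertices $v\in\sC\cap Q(r)$.

\begin{propn}\label{p:harm}
For every vertex $y\in Q(r)$,
\[
\bE[\pi(y);\ \sC\text{ is thick}]\le CJ^{\theta-\gamma}(1+t/\Lambda)\,r^{-\gamma}.
\]
\end{propn}

\begin{proof}
For $w\in s\bZ^d$, let $I_w$ be the event that $x\lr y$ and that $\sC(x)$ contains a connected subgraph $\beta_w\subset Q(w,2Ls)$ and a vertex $v_w$ with these properties:
\begin{itemize}
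\item $R(A,v_w)\le t$, and $v_w$ is connected to $\beta_w$ within $Q(w,D)$;
\item there are sets $W_1,W_2$ with $R_{\beta_w}(W_1,W_2)\ge\Lambda$, such that each path from $A$ to $y$ contains a subpath in $\beta_w$ from $W_1$ to $W_2$.
\end{itemize}
Suppose that $I_w$ occurs for $n$ points $w$ whose cubes $Q(w,D)$ are disjoint. Fix a path from $A$ to $y$, and let $\beta_{w_0}$ be the last of these $n$ subgraphs that it visits. Any path from $A$ to $v_{w_0}$ can then be continued to $y$ without meeting the other $n-1$ subgraphs. It must therefore already cross all of them. By Lemma \ref{l:el}(c), $(n-1)\Lambda\le t$. Hence
\begin{equation}\label{e:Iup}
\sum_w\bP(I_w)\le C(1+t/\Lambda)\,\bP(x\lr y)\le C(1+t/\Lambda)\,r^{-2\gamma}.
\end{equation}

We bound the same sum from below by adding two loops to the soup. For $z\in s\bZ^d$, let $\pi(y,z)$ be the contribution to $\pi(y)$ from $\{S_\sigma\in Q(z,s)\}$. Condition on a thick cluster $\sC$ with $\pi(y,z)>0$. Let $v$ be a point of $V$ nearest to $z$. Then $\dist(z,v)$ is within $ds$ of $D$, and $\sC$ avoids $B(z,0.8D)$. Let $w\in s\bZ^d$ be nearest to the point at distance $0.6D$ from $z$ on the segment from $z$ to $v$. We make four choices.

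\emph{The bead.} The loops outside $\sC$ form a soup killed on $\sC$. This can be obtained from a full soup by deleting the loops that meet $\sC$, which leaves clusters contained in $Q(w,2Ls)$ unchanged. By Lemma \ref{l:bead}, the expected number of $\Lambda$-beads in $Q(w,2Ls)$ is at least $c$. We sum over these beads, conditioning on one of them, $\beta$.

Follow the line through $b_1$ and $b_2$ outwards from each $b_i$ until it leaves $Q(w,4Ls)$. Continue these two segments outside $Q(w,3Ls)$ by polygonal lines of length at most $Cs$, the first ending at $v$ and the second at $z$. Let $U_1$ be the $2\eta_2s$-neighbourhood of the first line together with $Q(v,2s)$. Let $U_2$ be that of the second together with $Q(z,2s)$. Since $d\ge3$, we can arrange that $U_1\subset B(v,D/2)$, that $U_2\subset B(z,0.8D)$, and that $U_1$ and $U_2$ are at least $2\eta_2s$ apart. By (B1), $\beta\cap U_i\subset W_i$.

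\emph{The surrounding clusters.} We require that all clusters other than $\sC$ and $\beta$ that meet $U_1\cup Q(w,3Ls)$ have diameter at most $\eta_2s$. By \eqref{e:small}, this has conditional probability at least $c$. At most one bead satisfies this requirement. Let $Z$ be the closure of the union of $U_1\cup Q(w,3Ls)$ and all clusters meeting it, including $\sC$ and $\beta$. The remaining loops form a soup killed on $Z$.

\emph{The cluster of $y$.} Apart from the closure of $\sC$, the set $Z$ lies in $B(v,0.6D)$. The Brownian paths counted by $\pi(y,z)$ avoid this ball, and $Z$ avoids $Q(z,4s)$. Hence $y\notin Z$ and $G_Z(y,z)\ge cs^{-2\gamma}\pi(y,z)$. Apply Corollary \ref{c:root}(b) to the field killed on $Z$, on the event $\{1\le\varphi_y/\sqrt{G_Z(y,y)}\le2\}$. The parameter $u$ there lies between $cs^\gamma G_Z(y,z)$ and $Cs^{-\gamma}$. So, with conditional probability at least $cs^{-\gamma}\pi(y,z)$,
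\[
\capa(\sC(y)\cap Q(z,s))\ge cs^{2\gamma}.
\]

\emph{The two loops.} Let $F_1,F_2$ be disjoint compact subsets of a domain $U$. Let $H_{12}$ be the hitting kernel from $F_1$ to $F_2$ for Brownian motion killed on leaving $U$, and define $H_{21}$ similarly. The intensity of loops in $U$ meeting both sets is a constant multiple of $\sum_{j\ge1}j^{-1}\operatorname{tr}(H_{12}H_{21})^j$; see \cite{LJ}. We keep the first term, and use the Harnack inequality along $U_1$ and $U_2$. With thickness and (B2), this gives:
\begin{itemize}
\item loops $\ell_1\subset U_1$ meeting $\Gamma(v,s)$ and $\beta\cap Q(b_1,\eta_2s)$ have intensity at least $cJ^{-\theta}$;
\item loops $\ell_2\subset U_2$ meeting $\sC(y)\cap Q(z,s)$ and $\beta\cap Q(b_2,\eta_2s)$ have intensity at least $c$.
\end{itemize}

Add $\ell_1$ and $\ell_2$ to the soup. They lie in the interior of $Q(r)$, so $A$ is unchanged, and $R(A,v)$ does not increase. Now $x\lr y$. Among the original clusters that meet $\ell_1$, none contains $y$ and only $\beta$ meets $\ell_2$. A path from $A$ to $y$ must visit $\ell_1$. After its last visit, it must pass through $\beta$ from $W_1$ to $W_2$. Thus $I_w$ occurs in the new soup.

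In the new soup, $\ell_1$ and $\ell_2$ are the only loops that meet both $Q(w,2Ls)$ and the complement of $Q(w,4Ls)$. So they are determined by that soup and $w$. Also, boundedly many $z$ can give rise to each $w$. The Mecke formula for Poisson processes therefore yields
\[
\sum_w\bP(I_w)\ge cJ^{-\theta}s^{-\gamma}\sum_z\bE[\pi(y,z);\ \sC\text{ is thick}].
\]
Comparing this with \eqref{e:Iup} completes the proof.
\end{proof}

The first consequence is that beads of the right resistance exist at all scales.

\begin{cor}\label{c:rec}
For all large $r$, there is a record in $[r,Cr]$.
\end{cor}

\begin{proof}
We first show that, for admissible $(s,\Lambda)$ and $J\ge C$,
\begin{equation}\label{e:growth}
\lambda(Js)\ge cJ^{\gamma-\theta}\Lambda .
\end{equation}
Put $r=Js$. By \eqref{e:cross}, some cluster $\sC$ joins $Q(r/2)$ to $\partial Q(4r)$ with probability at least $c_0>0$. Fix a small $\eps$, and put $t=\eps^{-1}\lambda(r/\eps)$. By \eqref{e:cross} and Propositions \ref{p:unif} and \ref{p:up}, outside an event of probability $c_0/2$, every such cluster has the following properties when $J$ is large. It avoids $Q(\eps r)$, lies in $Q(r/\eps)$, has resistance diameter at most $t$, and is thick. It has at least $\eps r^{d_f}$ vertices in $Q(4r)\setminus Q(2r)$, and $\capa(\sC\cap Q(2r/3))\ge\eps r^{2\gamma}$.

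Take $V=\{v\in\sC:R(A,v)\le t\}$ and $y=0$. For a cluster as above, $V$ consists of all its vertices, and so $\pi(0)\ge c\eps$. Summing Proposition \ref{p:harm} over $x$ gives
\[
c\,r^{d_f}\le CJ^{\theta-\gamma}(1+t/\Lambda)\,r^{d-\gamma}.
\]
Since $t\le C\lambda(r)$, this proves \eqref{e:growth}.

Recall that $\gamma-\theta>a$. Taking $s=s_0$ and $\Lambda=s_0^{-2d}$ in \eqref{e:growth} shows that $\lambda(r)/r^a$ is unbounded. So there are infinitely many records. If $s\ge s_0$ is a record, then \eqref{e:growth} gives $\lambda(Js)>J^a\lambda(s)$ for a constant $J$. So there is another record in $(s,Js]$.
\end{proof}

The second consequence is that no crossing of an annulus is cheap.

\begin{propn}\label{p:low}
$\lim_{\delta\to0}\limsup_{r\to\infty}\bP\big(R(Q(r/2),\partial Q(4r))\le\delta\lambda(r)\big)=0$.
\end{propn}

\begin{proof}
We choose parameters in the following order: a large power $N$ of $8$, a small $\eps$, and a large $J_0$. We then let $r\to\infty$. Constants do not depend on these parameters. By Corollary \ref{c:rec}, there is a record $s$ with $J:=r/s\in[J_0,CJ_0]$. Put $t=J^{2\theta}\lambda(s)$. Let $\sG$ be the event that:
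\begin{itemize}
\item all clusters meeting $Q(4r)$ lie in $Q(Jr)$, and $X^*(Jr,s)\vee X^*(Jr,3Ls)\le t/4$;
\item for each $\rho=2^js\le100d\eps r$ with $j\ge0$, every vertex $v\in Q(r)$ with a $\rho$-arm satisfies
\begin{equation}\label{e:G}
\capa\Gamma(v,\rho)\ge(\rho/r)^\theta\rho^{2\gamma}.
\end{equation}
\end{itemize}
By \eqref{e:cross}, \eqref{e:Xstar} and Proposition \ref{p:unif}(b), $\bP(\sG^c)\le C(\eps+J^{-\gamma})$.

\emph{Step 1: exploring the cheap points.} Fix $x\in Q(4r)\setminus Q(2r)$, and define $\sC$ and $A$ as before. Set $K_0=A$. Obtain $K_{i+1}$ from $K_i$ by adding the closure of $\Gamma(v,3Ls)$ for each vertex $v\in K_i$ with $R_{K_i}(A,v)\le t+1$. These sets are partial clusters, and they stabilise at a partial cluster $K$. On $\sG$, all vertices $v$ of $K$ satisfy $R(A,v)\le3t$. We will apply Proposition \ref{p:harm} with $3t$ in place of $t$. We take $V$ to be the vertex set of $K$ when the last bound holds, and $V=\varnothing$ otherwise.

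Suppose that $\sG$ occurs and that $K$ avoids $Q(r/2)$. Let $U$ be the outer vertex boundary in $\sC$ of $\{v\in K:R_K(A,v)\le t\}$. It separates $A$ from $Q(r/2)$, and $R(A,U)=R_K(A,U)$. Each $v\in U$ satisfies $t<R_K(A,v)\le t+1$, so $\Gamma(v,3Ls)\subset K$. Hence $\Gamma(v,s)$ has $R_K$-diameter at most $t/4$. By Proposition \ref{p:unif}(a), $U$ is covered by $n_1$ of these sets, where $n_1$ does not depend on $x$ and is tight for fixed $J_0$. Lemma \ref{l:el}(a) gives
\begin{equation}\label{e:blocked}
R(A,Q(r/2))\ge t/(4n_1).
\end{equation}

\emph{Step 2: $K$ is hard to hit.} Let $q$ be the probability, given $K$, that Brownian motion from $0$ visits a vertex within distance $\eps r$ of $K$ before leaving $Q(3r/4)$. We claim that
\begin{equation}\label{e:q}
\bE[q;\sG]\le C\big(\eps^\theta+\eps^{-d-\theta}J^{-7\theta}\big)r^{-\gamma}.
\end{equation}
By Lemma \ref{l:lin}, $\dist(0,K)\le\eps r$ with probability at most $C\eps^\gamma r^{-\gamma}$. Otherwise, run the Brownian motion to the first such vertex. If this happens before it leaves $Q(3r/4)$, let $Y$ be the nearest point of the grid $(\eps r/10d)\bZ^d$. In all other cases $Y$ is undefined, and quantities involving it are taken to be zero. The probability that $Y$ is defined is at most $Cr^{-\gamma}$, by \eqref{e:cross}. By the Harnack inequality and optional stopping,
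\[
\bE h_K(Y)\le C\,\bE h_K(0)\le Cr^{-2\gamma}.
\]

Run a further independent Brownian motion $S$ from $Y$. Let $H$ be the event that $\sG$ occurs, $Y$ is defined, and $S$ hits $\sC$ before leaving $Q(Y,20\eps r)$. Since $\eps r/2\le\dist(Y,K)\le2\eps r$, \eqref{e:G} gives
\begin{equation}\label{e:Hlow}
\bP(H)\ge c\,\eps^\theta\,\bP(\sG,\ Y\text{ is defined}).
\end{equation}

For an upper bound, call a vertex $w$ \emph{alarming} if $\dist(w,K)\ge D/2$ and $\dist(w,\sC)\le0.95\dist(w,K)$. On $H$, either $S$ satisfies \eqref{e:pi} with $y=Y$, or it visits an alarming vertex before hitting $\sC$. Indeed, if $S$ hits $\sC$ before time $\sigma$, then the last vertex visited beforehand is alarming. If it does not, and $\dist(S_\sigma,\sC)<0.9D$, then $S_\sigma$ is alarming. Sum Proposition \ref{p:harm} over the $C\eps^{-d}$ possible values of $Y$. As $3\theta-\gamma=-7\theta$, the first alternative contributes at most $C\eps^{-d}J^{-7\theta}r^{-\gamma}$ to $\bP(H)$.

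For the second alternative, fix $\rho=2^js\in[D/4,100d\eps r]$. Let $w_1,w_2,\dots$ be the successive vertices visited by $S$, before it hits $K$ or leaves $Q(Y,20\eps r)$, that have $\dist(w_i,K)\in[\rho,2\rho)$ and are at distance at least $\rho/100$ from all earlier $w_i$. If $S$ visits an alarming vertex at this range of distances from $K$, then for some $i$,
\begin{equation}\label{e:alarm}
\sC\text{ meets }B\big(w_i,\,0.98\dist(w_i,K)\big).
\end{equation}
The $w_i$ depend only on $K$ and the Brownian motions. Cover the ball in \eqref{e:alarm} by boundedly many small cubes, and use Lemma \ref{l:lin} and the Harnack inequality. Given $\sF_K$ and the Brownian motions, \eqref{e:alarm} then has probability at most $C\rho^\gamma h_K(w_i)$. By optional stopping, $\bE h_K(w_i)\le\bE h_K(Y)\le Cr^{-2\gamma}$. So the probability that \eqref{e:alarm} holds for some $i\le(r/\rho)^{3\theta}$ is at most $C(\rho/r)^{7\theta}r^{-\gamma}$.

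Larger indices are rarely reached. Condition on a field in $\sG$. By \eqref{e:G}, from each $w_i$ the Brownian motion hits $\sC$ before moving distance $10d\rho$ with probability at least $c(\rho/r)^\theta$. In one such attempt it passes boundedly many of the $w_i$. So the expected number of $w_i$ visited before hitting $\sC$ is at most $C(r/\rho)^\theta$. By Markov's inequality, the probability that $\sG$ occurs, $Y$ is defined, and this number exceeds $(r/\rho)^{3\theta}$ is at most $C(\rho/r)^{2\theta}r^{-\gamma}$.

Summing over $\rho$, we obtain $\bP(H)\le C(\eps^{2\theta}+\eps^{-d}J^{-7\theta})r^{-\gamma}$. With \eqref{e:Hlow}, this proves \eqref{e:q}.

\emph{Step 3: $K$ does not cross.} If $\capa(K\cap Q(2r/3))>N^{-6\gamma}r^{2\gamma}$, then $q\ge cN^{-6\gamma}$. For large $J_0$, Lemma \ref{l:expl}(a) applies to $(K_i)$. The set $A$ reaches $Q(r)$ with probability at most $Cr^{-\gamma}$. By \eqref{e:sinh}, the hypothesis on $h_A(0)$ fails with probability at most $CN^{-1}r^{-\gamma}$. Therefore
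\[
\bP\big(\sG,\ K\text{ meets }Q(r/2)\big)\le CN^{-1}r^{-\gamma}+CN^{6\gamma}\bE[q;\sG].
\]
By \eqref{e:q} and the order of the parameters, the right-hand side is an arbitrarily small multiple of $r^{-\gamma}$. So, with high probability, the number of $x$ whose exploration reaches $Q(r/2)$ is an arbitrarily small multiple of $r^{d_f}$.

Consider the components of $\{\varphi\ne0\}\setminus Q(r)$ that join $Q(r)$ to $\partial Q(4r)$. By Proposition \ref{p:unif}(c), with high probability each of them has more vertices in $Q(4r)\setminus Q(2r)$ than this. Each is then, up to closure, the set $A$ of some $x$ for which \eqref{e:blocked} holds. The number $n_2$ of these components is tight, since $\bE|\sA(r)|\le Cr^{d_f}$. Every crossing from $\partial Q(4r)$ to $Q(r/2)$ starts in one of them. Hence
\[
R(Q(r/2),\partial Q(4r))\ge t/(4n_1n_2).
\]
Finally, $t\ge c_{J_0}\lambda(r)$ by \eqref{e:lam}.
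\end{proof}

\section{Tightness of IIC law under rescaling}\label{s:tight}

We first transfer our estimates to the IIC.

\begin{lem}\label{l:iic}
Let $E$ be an event depending on the graph $\Gamma(0,r)$. Let $E'$ be the event that $\Gamma(x,r)-x$ belongs to $E$ for some $x\in\sA(r)$. Then $\IP(E)\le C\,\bP(E')^{1/8}$.
\end{lem}

\begin{proof}
Let $K$ be the closure of $\Gamma(0,r)$. Fix $y\in\partial Q(4r)$, and put $u=r^\gamma h_K(y)$. This vanishes unless $0$ has an $r$-arm, and $\bE u^2\le Cr^{-\gamma}$ by \eqref{e:sinh}. For large $n$ we have $h_K\le C(r/n)^{2\gamma}h_K(y)$ on $\partial Q(n)$. So Lemma \ref{l:lin} gives
\[
\bP(0\lr\partial Q(n)\mid\sF_K)\le C(r/n)^\gamma u.
\]
Also $\bP(0\lr\partial Q(n))\ge cn^{-\gamma}$, by Corollary \ref{c:root}(b). Letting $n\to\infty$,
\[
\IP(E)\le Cr^\gamma\bE[u;E]\le C\big(r^\gamma\,\bP(E,\ 0\lr\partial Q(r))\big)^{1/2}.
\]
By translation invariance, the bracket is at most $Cr^{-d_f}\bE[|\sA(r)|;E']$. Now use Proposition \ref{p:unif}(d).
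\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We use Lemma \ref{l:iic} at a large multiple of the scale $r$. Part (a) follows from \eqref{e:Xstar} and \eqref{e:lam}, because $\bP(X^*(Mr,\delta r)\ge b\lambda(r))\le C_{M,b}\,\delta^{ap-d}$.

For (b), put $\rho=br/10$, and cover $Q(Mr)$ by cubes $Q(z,\rho/2)$. If $v$ lies in one of them and $d^S(v,w)\ge br$, then every path from $v$ to $w$ reaches $\partial Q(z,4\rho)$. So (b) follows from Proposition \ref{p:low}.

In (c), the two resistance bounds are \eqref{e:Xstar} and Proposition \ref{p:low}. The upper bounds on volumes follow from $\bE|\sA(r)|\le Cr^{d_f}$, and the lower bounds from Proposition \ref{p:unif}(c).
\end{proof}

We now recall the topology. Its elements are quintuplets $(F,R_F,\mu_F,\psi_F,o)$. Here $(F,R_F)$ is a metric space whose closed bounded sets are compact, $\mu_F$ is a locally finite measure, $\psi_F:F\to\bR^d$ is continuous, and $o\in F$. Convergence means that, for almost every $T$, the closed balls of radius $T$ about the roots can be embedded isometrically into a common space in such a way that the following converge: the roots, the sets in the Hausdorff distance, the measures weakly, and the maps uniformly along correspondences of vanishing displacement.

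A family with $\psi_F(o)=0$ is precompact if, on each ball about the root, the covering numbers and masses are bounded and the maps are equicontinuous. This combines Gromov--Hausdorff--Prohorov compactness with the Arzel\`a--Ascoli argument; see \cite[Section 3]{BCK}, \cite{ALW} and \cite[Section 7]{Cr}.

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{main2}(c) and \eqref{e:lam}, for each $T$,
\begin{equation}\label{e:escape}
\lim_{M\to\infty}\inf_r\IP\big(R_\sI(0,\partial Q(Mr))\ge T\lambda(r)\big)=1 .
\end{equation}
So a fixed ball of the rescaled metric lies in $\Gamma(0,Mr)$ with high probability, for large $M$. By Proposition \ref{p:unif}(a) and Lemma \ref{l:iic}, this set is covered by a tight number of sets $\Gamma(v,\delta r)$. Theorem \ref{main2}(a) then bounds the covering numbers. Part (c) bounds the masses, and part (b) gives equicontinuity. This proves tightness.

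Take a convergent subsequence, realised so that the convergence is almost sure. By Theorem \ref{main2}(a) and (c), the masses of balls of a fixed radius are bounded below, locally uniformly. So $\mu_F$ has full support. The sets $\Gamma(0,Mr)$ have tight rescaled diameters and are connected by steps of vanishing length. Hence $F$ is connected, and by \eqref{e:escape} it is unbounded.

Suppose that $\psi_F$ is constant on a connected set with more than one point. Then there is $b>0$ such that, for each $\delta$, a fixed bounded part of that set contains a $\delta$-chain whose ends are at distance at least $b$. Approximate this chain in $\sI$. Its vertices lie within $o(r)$ of each other. By Theorem \ref{main2}(b), its ends are at $d^S$-distance a small multiple of $r$. For small $\delta$, this contradicts Theorem \ref{main2}(a). So (c) holds.

It remains to identify $R_F$. On a finite subset of $F$, it is a limit of resistance metrics of finite networks, namely traces of the rescaled clusters. The conductance between two points of such a network is at most their inverse resistance. So the conductances converge along a subsequence, and $R_F$ is a resistance metric on each finite set. It therefore comes from a resistance form, whose energy is the supremum of the energies of its traces \cite{Ki}.

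Let $x\in F$ and $\delta>0$. The proof of Lemma \ref{l:el}(a) and the bound on covering numbers give functions of bounded energy on the approximating networks that equal $1$ at $x$ and vanish off the ball of radius $2\delta$ about it. These functions are uniformly H\"older continuous. A subsequential limit has the same two properties, and has finite energy by convergence of the traces. By the Stone--Weierstrass theorem, the form is regular.
\end{proof}

\section{Simple random walk scaling limit}\label{s:srw}

We use the following result of Croydon \cite[Theorems 1.2 and 7.2]{Cr}. Suppose that random quintuplets $(F_n,R_n,\mu_n,\psi_n,o_n)$ converge in distribution. Suppose that all the metrics, including the limit, come from regular resistance forms, and that all the measures have full support. Suppose also that, for every $T$,
\begin{equation}\label{e:nonexp}
\lim_{T'\to\infty}\liminf_{n\to\infty}\IP\big(R_n(o_n,B_n(o_n,T')^c)\ge T\big)=1,
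\end{equation}
where $B_n$ denotes a ball for $R_n$. Then the associated processes converge, after embedding into a common space. The annealed laws of their images under the maps converge in the Skorohod space $D(\bR_+,\bR^d)$.

\begin{proof}[Proof of Theorem \ref{main3}]
(a) For fixed $M$, the set $\Gamma(0,Mr)$ has tight diameter in the rescaled metric. So the complement of a large ball lies outside it with high probability, and \eqref{e:nonexp} follows from \eqref{e:escape}. The other hypotheses are given by Theorem \ref{main1}.

The process associated with $\lambda(r)^{-1}R_\sI$ and $r^{-d_f}\mu_\sI$ is the simple random walk with jump rate $\lambda(r)r^{d_f}$. By the law of large numbers, we may replace it by the discrete time walk. Its jumps have length at most $\lambda(r)^{-1}$ in the metric and $r^{-1}$ in $\bR^d$. So $X^F$ and $\psi_F(X^F)$ are continuous, and the convergence holds in $C(\bR_+,\bR^d)$. Tightness follows because every sequence of scales has a subsequence along which $\IP_r$ converges. The continuous transition density is given by \cite[Theorem 10.4]{Ki}.

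(b) We have $E_0^\sI\tau_r\le R_\sI(0,\partial Q(r))\,\mu_\sI(\Gamma(0,r))$, which is a tight multiple of $T(r)$ by Theorem \ref{main2}(c). Tightness of $T(r)/\tau_r$ follows from the tightness in (a).

Let $q_n$ be the transition density of $X^\sI$ with respect to $\mu_\sI$, and put $n=T(r)$. By the Cauchy--Schwarz inequality,
\[
q_{2n}(0,0)\ge P_0^\sI(\tau_{Mr}>n)^2/\mu_\sI(\Gamma(0,Mr)).
\]
By (a), the numerator exceeds $1/4$ with high probability when $M$ is large. This gives the lower bound on the return probability.

For the upper bound we use a standard argument. Let $f=q_{2n}(0,\cdot)+q_{2n+1}(0,\cdot)$. The spectral theorem shows that the energy of $f$ is at most $f(0)/n$. Some $y\in\Gamma(0,r)$ has $f(y)\le2/\mu_\sI(\Gamma(0,r))$, and $|f(0)-f(y)|^2\le R_\sI(0,y)f(0)/n$. Hence
\[
q_{2n}(0,0)\le\frac4{\mu_\sI(\Gamma(0,r))}+\frac1n\max_{y\in\Gamma(0,r)}R_\sI(0,y).
\]
By Theorem \ref{main2}(c), \eqref{e:Xstar} and Lemma \ref{l:iic}, this is a tight multiple of $r^{-d_f}$.
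\end{proof}

\end{document}
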